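\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem*{TLP}{Takens' Last Problem}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{thmA}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B$'$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Diff{\mathrm{Diff}^{\infty}}
\def\Int{\mathrm{Int}}
\def\ve{\varepsilon}

\begin{document}

\title[Wandering domains of finite codimension]
{Historic and physical wandering domains of finite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two statistical anomalies of surface diffeomorphisms are forced by finitely many equations.
One quadratic homoclinic tangency of a neutral saddle, subject to one resonance and an open condition, produces a contracting wandering domain in the basin of the Dirac measure of the saddle. This phenomenon has codimension three.
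A heteroclinic cycle of four area-contracting saddles produces a historic contracting wandering domain in finite codimension, which is a counterpart of Bowen's eye for diffeomorphisms.
We also prove that three equations are necessary for orbits which follow one quadratic tangency with comparable successive return times.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Persistence of historicity and physicality}
Let $M$ be a closed connected surface and $f\in\Diff(M)$. The statistics of a point $q$ are described by its empirical measures
\[
\frac1n\sum_{i=0}^{n-1}\delta_{f^i(q)}.
\]
The \emph{basin} of a measure $\nu$ is the set of points whose empirical measures converge to $\nu$ in the weak* topology, and $\nu$ is \emph{physical} if its basin has positive Lebesgue measure. A Dirac physical measure is \emph{non-trivial} if it sits on a saddle. Following Ruelle \cite{R01}, a point whose empirical measures diverge has \emph{historic behaviour}.

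\begin{TLP}[\cite{T08}]
Can historic behaviour on a set of positive Lebesgue measure occur throughout a persistent class of smooth dynamical systems?
\end{TLP}

For planar flows, both anomalies have finite codimension. An attracting homoclinic loop gives a non-trivial Dirac physical measure, and Bowen's eye, which needs two saddle connections, gives historic behaviour \cite{Ga92,T94}. For a diffeomorphism, however, the coincidence of two separatrices amounts to infinitely many conditions.

Another source of examples is provided by wandering domains. A \emph{contracting wandering domain} is a non-empty connected open set $\mathbb D$ whose forward iterates are pairwise disjoint and have diameters tending to zero. We also require that its $\omega$-limit set is not a single periodic orbit. It is \emph{historic} if all its points have historic behaviour.
Colli and Vargas \cite{CV01} found such domains, with either anomaly, near a thick horseshoe with tangencies. Kiriki and Soma \cite{KS17} proved that historic ones occur densely in Newhouse domains of class $C^r$, $2\le r<\infty$. Berger and Biebler \cite{BB23} reached the smooth and analytic classes. Kiriki, Nakano and Soma \cite{KNS23} obtained both anomalies near a wild blender-horseshoe. For further developments see \cite{Ba22,KNS24,KLNSV25,ST26,Y26} and the survey \cite{Be26}.

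These constructions pass through an infinite sequence of adjustments, one for each return of the domain to the region of tangency. They yield dense sets of maps, but no description of such maps by finitely many equations. In the opposite direction, Guarino, Guih\'eneuf and Santiago \cite{GGS22}, following \cite{Sa18}, conjectured that non-trivial Dirac physical measures are $C^1$-meagre, and asked which configurations are responsible for them.

We show that finitely many equations are enough. A non-empty set $\mathcal S\subset\Diff(M)$ is called a \emph{class of codimension $K$} if $\mathcal S=\Phi^{-1}(0)$, where $\Phi$ is a continuous map from an open subset of $\Diff(M)$ to $\mathbb R^K$ such that
\begin{itemize}
\item $\Phi$ is smooth along every smooth family with finitely many parameters;
\item every $g\in\mathcal S$ lies in a smooth $K$-parameter family along which $\Phi$ is a local diffeomorphism at $g$.
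\end{itemize}

\begin{mthm}\label{A}
There is a class of codimension three in $\Diff(M)$, every element of which has a saddle fixed point $p$ and a contracting wandering domain contained in the basin of $\delta_p$. Among the diffeomorphisms isotopic to the identity there is such a class of codimension four.
\end{mthm}

\begin{mthm}\label{B}
There is a class of finite codimension in $\Diff(M)$, every element of which has a historic contracting wandering domain. The $\omega$-limit set of this domain is a heteroclinic cycle of four area-contracting saddles.
\end{mthm}

By invariance of the Brouwer degree, every continuous $K$-parameter family close to one in the definition above meets $\mathcal S$. So these phenomena cannot be removed from a family by perturbing it. In particular, an open set of three-parameter families contains maps with non-trivial Dirac physical measures. Both phenomena also occur for real-analytic diffeomorphisms, since smooth families can be approximated by analytic ones.

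\begin{rmk}
To our knowledge, these are the first classes of diffeomorphisms of finite codimension with either property. They are not open sets. Thus we do not solve Takens' problem in its strongest form, and we do not decide the conjecture of \cite{GGS22}. Our proof of Theorem \ref{B} gives codimension $56$, which we have not tried to minimise. The number three in Theorem \ref{A} is optimal in the restricted sense of Theorem \ref{C} below.
\end{rmk}

\subsection{Resonant tangencies}\label{ss.res}
Theorem \ref{A} comes from an explicit criterion. Let $p$ be a saddle fixed point of $f$ with multipliers $\sigma>1$ and $0<|\lambda|<1$. An \emph{$N$-normal chart} is a coordinate system near a closed rectangle $R$ centred at $p$ with the following property. Near $V=\{(x,y)\in R:(\sigma x,\lambda y)\in R\}$,
\begin{equation}\label{nf}
\begin{gathered}
f(x,y)=(\sigma xe^{\alpha},\lambda ye^{\beta}),\\
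\alpha=\sum_{i=1}^{N-1}a_i(xy)^i+(xy)^N\varphi,\qquad
\beta=\sum_{i=1}^{N-1}b_i(xy)^i+(xy)^N\psi,
\end{gathered}
\end{equation}
where $\varphi,\psi$ are smooth and $\sigma e^\alpha>1>|\lambda|e^\beta$. The chart is \emph{reduced} if all $a_i,b_i$ vanish. Such charts are classical, see for example \cite{GST07}. We prove the version that we need in Appendix \ref{apdx}.

\begin{lem}\label{chart}
Suppose that $(\sigma\lambda)^i\sigma^l\ne1$ and $(\sigma\lambda)^i\lambda^l\neq1$ for $1\le i<N$ and $l\ge1$. Then an $N$-normal chart exists. It can be taken reduced if also $(\sigma\lambda)^i\neq1$ for $1\le i<N$.

In either variant, the construction applies to every $g$ close to $f$ and uses only the restriction of $g$ to a neighbourhood of $V$. Along a smooth family the charts form a smooth family, which depends continuously on the given one. If $f$ already has the required form in an initial chart, then $R$ can be kept, and the construction returns the initial chart for every nearby $g$ of that form.
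\end{lem}

Thus a $1$-normal chart always exists, and a $2$-normal chart exists when $|\sigma\lambda|$ is close to $1$.

Suppose that $p$ has a quadratic homoclinic tangency. Choose on the orbit of tangency an \emph{exit point} $(z,0)\in\Int R$ and an \emph{entry point} $(0,w)=f^m(z,0)\in\Int R$. The \emph{excursion} $f^m$ has the form
\begin{equation}\label{exc}
f^m(z+\xi,y)=\bigl(cy+d_1\xi^2+d_2\xi y+d_3y^2+O_3,\ w+d_4\xi+d_5y+O_2\bigr),
\end{equation}
where $cd_1d_4\neq0$ and $O_l$ stands for $O((|\xi|+|y|)^l)$. We call the tangency \emph{resonant} if, in a $2$-normal chart,
\begin{enumerate}[\rm(R1)]
\item $\sigma\lambda=\ve$, where $\ve=\pm1$;
\item $cw\sigma^j=z$ for an integer $j\ge1$, which is even if $\ve=-1$;
\item $a_1+\sigma^jb_1=0$ if $\ve=1$.
\end{enumerate}
Put $\rho=\sigma^j$ and $\chi=(1+\ve)/2$. To a resonant tangency we attach the H\'enon map
\begin{equation}\label{H}
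H(X,Y)=\bigl(\rho^2(cY+d_1X^2+d_2wX+d_3w^2)+\chi ja_1z^2w,\ \rho(d_4X+d_5w)\bigr).
\end{equation}

\begin{thmA}
Suppose that $p$ has a resonant tangency and that $H$ maps some closed disc into its interior. Then $f$ has a contracting wandering domain contained in the basin of $\delta_p$.
\end{thmA}

The hypothesis on $H$ is open, and it holds whenever $H$ has an attracting fixed point. For $\ve=-1$ the only equations are the tangency itself, (R1) and (R2).

\begin{rmk}\label{credit}
For $j=0$, the conditions (R1)--(R3) are the \emph{global resonance} which produces infinitely many single-round periodic orbits of stable type. It was found by Gonchenko and Shilnikov \cite{GS05} for area-preserving maps, and by Muni, McLachlan and Simpson \cite{MMS21} for sinks, with the same codimensions three and four. Rescaling to a H\'enon map is standard in that theory. Our observation is that a shift $j\geq1$ sends each rescaled box into a deeper box instead of into itself. One equation then performs all the adjustments that a chain of boxes in the style of \cite{CV01} requires.
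\end{rmk}

Now let the quadratic tangency be arbitrary, with $|\sigma\lambda|\le1$, and use a $1$-normal chart. Its classical moduli \cite{Pa78,GS05} are
\[
\theta=-\frac{\log|\lambda|}{\log\sigma},\qquad
\tau=\frac{\log|z/(cw)|}{\log\sigma}.
\]
For a resonant tangency, $\theta=1$ and $\tau=j$. If the $\omega$-limit set of a point is the closure of the orbit of tangency, then the orbit of this point eventually alternates between excursions and passages through $V$, of lengths $n_k\to\infty$. We call the point \emph{tame} if, in addition, $n_{k+1}/n_k$ is bounded away from $0$ and $\infty$. The points given by Theorem A$'$ are tame.

\begin{mthm}\label{C}
If the tame points have positive Lebesgue measure, then for some $\delta>0$ there are infinitely many pairs of positive integers $(n,n')$ with
\begin{equation}\label{Liou}
|n'-\theta n-\tau|\le e^{-\delta n}.
\end{equation}
Moreover, the following hold.
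\begin{enumerate}[\rm(1)]
\item If the tame points with $\sup_k|n_{k+1}-n_k|<\infty$ have positive measure, then $\theta=1$ and $\tau$ is an integer.
\item In a smooth one-parameter family along which the quadratic tangency persists, the tame points form a null set for almost every parameter at which $(\theta,\tau)$ has non-zero derivative.
\end{enumerate}
\end{mthm}

So a positive measure set of tame points can persist along a smooth path only if the tangency is kept and both $\theta$ and $\tau$ are constant. These are three independent conditions.

\subsection{A cycle of four saddles}\label{ss.cycle}
Historic behaviour along a cycle calls for passages whose lengths grow geometrically. Consider saddle fixed points $P_i,Q_i$, indexed by $i\in\mathbb Z/2\mathbb Z$, with positive multipliers, with $\sigma\lambda<1$, and with pairwise disjoint reduced $7$-normal charts. In each chart, let $(1,0)$ be an interior point, and take it as the exit point. Suppose that $f$ sends a neighbourhood of the exit point of $P_i$ into the interior of the chart of $Q_i$, and a neighbourhood of that of $Q_i$ into the interior of the chart of $P_{i+1}$. Write these two maps in coordinates as $T_i$ and $F_i=(F_i^1,F_i^2)$. We impose the equations
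\begin{enumerate}[\rm(B1)]
\item $\sigma(Q_i)=\sigma(P_i)=:\sigma_i$ and $\lambda(Q_i)=\sigma_{i+1}^{-2}$;
\item $T_i(1+\xi,0)=\bigl(\xi+O(\xi^4),\ 1+O(\xi^7)\bigr)$;
\item $F_i^1(1+\xi,y)=y+y^2+O_5$;
\end{enumerate}
and the open conditions
\begin{equation}\label{open}
\lambda(P_i)<\sigma_i^{-7},\qquad \sigma_{i+1}^{2}<\sigma_i^{2.4}.
\end{equation}
The number of equations is $2(2+11+15)=56$. Put $\nu_i=(\delta_{P_i}+\delta_{Q_i})/2$.

\begin{thmB}
Under {\rm(B1)--(B3)} and \eqref{open}, $f$ has a contracting wandering domain which accumulates on the cycle. The empirical measures of each of its points accumulate on both $\frac23\nu_0+\frac13\nu_1$ and $\frac13\nu_0+\frac23\nu_1$.
\end{thmB}

Doubling the length of a passage through a relation $\lambda=\sigma^{-2}$ is borrowed from the figure-eight example of \cite{GGS22}. There the excursion is exactly affine, which is a condition of infinite codimension. Here the boxes shrink so fast that only finite jets matter. The passage near $P_i$ erases the dependence on the preceding tangency, and the term $y^2$ in (B3) supplies the position needed for the passage near $Q_{i+1}$.

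Section \ref{s2} collects estimates near a saddle. The wandering domains are constructed in Section \ref{s3}, and their statistics are computed in Section \ref{s4}, which proves Theorems A$'$ and B$'$. Section \ref{s5} deduces Theorems \ref{A} and \ref{B}. Theorem \ref{C} is proved in Section \ref{s6}.

\section{Passages and cycles}\label{s2}

\subsection{Passages}
Fix an $N$-normal chart of a saddle with $|\sigma\lambda|\le1$. Fix also points $(z,0)$ and $(0,w)$ in $\Int R$, with $zw\neq0$.

\begin{lem}\label{pass}
Let $n$ be large, put $h=\sigma^{-n}$, and let $(\sigma^nx,y)$ lie in a fixed small neighbourhood of $(z,w)$. Then $(x_i,y_i)=f^i(x,y)$ belongs to $V$ for $0\le i<n$, and
\[
x_i=\sigma^ixe^{E_i},\quad y_i=\lambda^iye^{E_i'},\quad E_i,E_i'=O(nh)\qquad(0\le i\le n).
\]
Furthermore:
\begin{enumerate}[\rm(1)]
\item If the chart is reduced, then $E_n,E_n'=O(nh^N)$.
\item If $N=2$, $\sigma\lambda=\ve=\pm1$, and $n$ is even in the case $\ve=-1$, then
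\[
E_n=\chi a_1nxy+O(n^2h^2),\qquad E_n'=\chi b_1nxy+O(n^2h^2).
\]
\item In the coordinates $(\log|x|,\log|y|)$, the derivative of $f^n$ is $\mathrm{Id}+O(nh)$.
\end{enumerate}
\end{lem}

\begin{proof}
While the orbit stays in $V$, we have $E_i=\sum_{l<i}\alpha(x_l,y_l)$ and $E_i'=\sum_{l<i}\beta(x_l,y_l)$. As long as $|E_l|,|E_l'|\le1$, we also have $|x_ly_l|\le e^2|xy|=O(h)$. Since $\alpha,\beta=O(|xy|)$, induction gives $E_i,E_i'=O(nh)$. In particular the orbit stays in $V$ for $i<n$.

In a reduced chart each summand is $O(h^N)$, which gives (1). In the situation of (2), $x_ly_l=\ve^lxy+O(nh^2)$ and $\sum_{l<n}\ve^l=\chi n$, which gives the formulas. Finally, $x\partial_x$ and $y\partial_y$ applied to $\alpha$ or $\beta$ give $O(|xy|)$. So each step has derivative $\mathrm{Id}+O(h)$ in logarithmic coordinates, and (3) follows.
\end{proof}

\subsection{Domains which follow a cycle}
Consider a cyclic list of saddles with $|\sigma\lambda|\le 1$ and with pairwise disjoint normal charts. Suppose that each has an exit point $(z,0)$ and an entry point $(0,w)$, and that $f^m$ sends each exit point to the entry point of the next saddle. Let $p_1,p_2,\dots$ run periodically through the list. For integers $\ell_k\to\infty$, put $S_k=\sum_{i=1}^k(m+\ell_i)$.

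We say that an open disc $\mathbb D$ \emph{follows the cycle with lengths $\ell_k$} if $f^{S_{k-1}+m}(\mathbb D)$ lies in the chart of $p_k$ and, on this set, $(\sigma^{\ell_k}x,y)-(z,w)$ tends to zero uniformly as $k\to\infty$. Here $\sigma,z,w$ are the data of $p_k$.

\begin{lem}\label{follow}
Such a disc $\mathbb D$ is a contracting wandering domain. The $\omega$-limit set of each of its points consists of the saddles and the connecting orbits. For every $r>0$, the number of times $t\in[S_{k-1},S_k)$ with $f^t(\mathbb D)\not\subset B(p_k,r)$ is bounded independently of $k$.
\end{lem}

\begin{proof}
By Lemma \ref{pass}, for $0\le i\le\ell_k$ the set $f^{S_{k-1}+m+i}(\mathbb D)$ is within distance $o(1)$ of the point $(\sigma^{i-\ell_k}z,\lambda^iw)$, uniformly in $i$. In particular $f^{S_k}(\mathbb D)$ is within $o(1)$ of the exit point of $p_k$. Its next $m$ iterates are therefore within $o(1)$ of the corresponding points of the connecting orbit. This proves every assertion except disjointness.

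Let $O$ be a small neighbourhood of the exit point of $p_1$. By the description above, the large times at which a point of $\mathbb D$ visits $O$ are exactly the $S_k$ with $p_k=p_1$. This set of times is the same for all points of $\mathbb D$. If $f^t(\mathbb D)$ met $f^{t'}(\mathbb D)$ for some $t<t'$, then the set would be eventually invariant under translation by $t'-t$. This is impossible, since its gaps tend to infinity.
\end{proof}

\section{Contracting wandering domains}\label{s3}

\subsection{Arithmetic growth}
Let $f$ have a resonant tangency. In this subsection $n$ is even if $\ve=-1$, so that $\lambda^n=\sigma^{-n}$. With $h=\sigma^{-n}$ and $s_n=\chi nhzw$, define
\[
\Psi_n(X,Y)=\bigl(z+hX,\ h(w+b_1ws_n+hY)\bigr).
\]

\begin{prop}\label{resc}
Uniformly on compact subsets of the $(X,Y)$-plane,
\[
\Psi_{n+j}^{-1}\circ f^{m+n+j}\circ\Psi_n=H+O(n^2\sigma^{-n}).
\]
\end{prop}

\begin{proof}
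Write $n'=n+j$, $h'=h/\rho$ and $Z=cY+d_1X^2+d_2wX+d_3w^2$. Let $(\bar x,\bar y)=f^m\circ\Psi_n(X,Y)$. By (R2) we have $chw=h'z$, so \eqref{exc} gives
\begin{equation}\label{bar}
\begin{aligned}
\bar x&=h'\bigl(z+zb_1s_n+\rho^2h'Z\bigr)+O(nh^3),\\
\bar y&=w+\rho h'(d_4X+d_5w)+O(nh^2).
\end{aligned}
\end{equation}
Hence $\chi n'\bar x\bar y=s_{n'}+O(n^2h^2)$. By Lemma \ref{pass}\,(2), the point $(\tilde x,\tilde y)=f^{n'}(\bar x,\bar y)$ satisfies
\begin{align*}
\tilde x&=z+z(b_1s_n+a_1s_{n'})+\rho^2h'Z+O(n^2h^2),\\
\tilde y&=h'\bigl(w+b_1ws_{n'}+\rho h'(d_4X+d_5w)+O(n^2h^2)\bigr).
\end{align*}
By (R3),
\[
b_1s_n+a_1s_{n'}=\chi h'zw\bigl((a_1+\rho b_1)n+ja_1\bigr)=\chi ja_1zwh'.
\]
Applying $\Psi_{n'}^{-1}$ and comparing with \eqref{H}, we obtain the assertion.
\end{proof}

\begin{thm}\label{WD1}
Under the hypotheses of Theorem {\rm A$'$}, there is an open disc which follows the homoclinic cycle with lengths $\ell_k=n_0+jk$.
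\end{thm}

\begin{proof}
Let $\Delta$ be a closed disc with $H(\Delta)\subset\Int\Delta$. By Proposition \ref{resc}, there is $n_0$ such that
\[
f^{m+n+j}(\Psi_n(\Delta))\subset\Psi_{n+j}(\Int\Delta)
\]
for all $n=n_0+jk$, $k\ge0$. Take $\mathbb D=\Psi_{n_0}(\Int\Delta)$. The required uniform convergence follows from \eqref{bar}.
\end{proof}

\subsection{Geometric growth}
Assume (B1)--(B3) and \eqref{open}. The entry point of $Q_i$ is $(0,1)$, and that of $P_{i+1}$ is $F_i(1,0)=(0,w_i)$. Indices of saddles and multipliers are read modulo $2$. For a large $n_0$, put
\[
n_k=2^kn_0,\qquad t_k=\sigma_k^{-n_k}.
\]
By (B1) and \eqref{open},
\begin{equation}\label{tk}
\lambda(Q_k)^{n_k}=t_{k+1},\qquad t_{k+2}=t_k^4,\qquad t_{k+1}\ge t_k^{2.4},\qquad \lambda(P_k)^{n_k}\le t_k^7 .
\end{equation}
In the chart of $Q_k$, define the open rectangle
\[
\mathbb D_k=\bigl\{\bigl(1+\xi,\ t_{k+1}(1+\eta)\bigr):\ |\xi|<t_{k+1},\ |\eta|<t_k^{6.5}\bigr\}.
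\]

\begin{thm}\label{WD2}
If $n_0$ is large enough, then $f^{2n_{k+1}+2}(\mathbb D_k)\subset\mathbb D_{k+1}$ for every $k\ge0$. The rectangle $\mathbb D_0$ follows the cycle $P_1,Q_1,P_0,Q_0$ with lengths $n_1,n_1,n_2,n_2,\dots$.
\end{thm}

\begin{proof}
Write $n=n_{k+1}$, $t=t_{k+1}$ and $u=t\,t_{k+2}$. The symbol $o$ refers to $n\to\infty$ and is uniform on $\mathbb D_k$. By \eqref{tk}, we have $u\ge t^{3.4}$ and
\[
t_k^{6.5}=t_k^{0.1}\,t_k^{2.4}\,t_k^4\le t_k^{0.1}u .
\]
Thus $\eta$, $t^4$ and $nt^7$ are all $o(u)$. We follow a point of $\mathbb D_k$ through four stages.

\emph{The excursion $F_k$.} Both $\xi$ and the second coordinate of the point are $O(t)$. By (B3), the first coordinate of the image is $t(1+\eta)+t^2(1+\eta)^2+O(t^5)$. Hence the image is
\[
\bigl(t(1+t+o(u)),\ w_k+O(t)\bigr).
\]

\emph{The passage near $P_{k+1}$.} Since $\sigma_{k+1}^{n}=1/t$, Lemma \ref{pass}\,(1) and \eqref{tk} show that after $n$ steps the point is
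\[
\bigl(1+t+o(u),\ O(t^7)\bigr).
\]

\emph{The excursion $T_{k+1}$.} By (B2) and the mean value theorem in the second variable, the image is
\[
\bigl(t+o(u),\ 1+O(t^7)\bigr).
\]

\emph{The passage near $Q_{k+1}$.} Lemma \ref{pass}\,(1) and \eqref{tk} show that after $n$ more steps the point is
\[
\bigl(1+o(t_{k+2}),\ t_{k+2}(1+O(nt^7))\bigr).
\]
Since $nt^7=o(t^{6.5})$, this point lies in $\mathbb D_{k+1}$ when $n_0$ is large. The first and third stages give the uniform convergence needed to follow the cycle.
\end{proof}

\section{Statistics along the cycles}\label{s4}
By Lemma \ref{follow}, the domains of Theorems \ref{WD1} and \ref{WD2} are contracting wandering domains which accumulate on their cycles. It remains to compute their empirical measures.

\subsection{Physicality}
\begin{proof}[Proof of Theorem A$'$]
Let $q$ belong to the disc of Theorem \ref{WD1}, and let $r>0$. Suppose $S_{k-1}\le n<S_k$. By Lemma \ref{follow}, at most $O(k)$ of the first $n$ iterates of $q$ lie outside $B(p,r)$. On the other hand, $n\ge S_{k-1}\geq jk(k-1)/2$. So the proportion of such iterates tends to zero. Since $r$ is arbitrary, the empirical measures of $q$ converge to $\delta_p$.
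\end{proof}

\subsection{Historicity}
\begin{proof}[Proof of Theorem B$'$]
Let $q\in\mathbb D_0$, and let $\phi$ be a continuous function. The orbit of $q$ takes $2n_l+2$ steps to go from $\mathbb D_{l-1}$ to $\mathbb D_l$. By Lemma \ref{follow}, the sum of $\phi$ over these steps is $2n_l\int\phi\,d\nu_l+o(n_l)$. The orbit reaches $\mathbb D_k$ at time $(4+o(1))n_k$, and the average of $\phi$ up to that time is
\[
\sum_{l=1}^k2^{l-k-1}\int\phi\,d\nu_l+o(1)
=\frac23\int\phi\,d\nu_k+\frac13\int\phi\,d\nu_{k+1}+o(1).
\]
Letting $k$ run through the even and the odd integers gives the two limits.
\end{proof}

\section{Counting the equations}\label{s5}

\subsection{Models}\label{ss.model}
We first explain how to realise prescribed local data on $M$. For each saddle, take a copy of $R=[-2,2]^2$. These copies are placed disjointly, with the same orientation, in one coordinate disc of $M$. Define $f(x,y)=(\sigma x,\lambda y)$ near $V$, with $\sigma\ge4$ and $|\lambda|\le1/4$. The exit point $(1,0)$ lies outside $V$, and the entry point $(0,1)$ lies outside $f(V)$. On a small closed disc about each exit point, define $f$ as a prescribed excursion of length $m=1$, which sends that point to the next entry point.

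This defines an embedding of finitely many disjoint discs into the coordinate disc. If it preserves orientation on all of them, it extends to a diffeomorphism of $M$ isotopic to the identity, by the disc theorem \cite[Chapter 8]{Hi76}. If it reverses orientation on all of them, it also extends. Indeed, every closed surface has a diffeomorphism which acts as a reflection on the coordinate disc, and composing with it reduces us to the first case.

The images of the discs are disjoint. So any small smooth deformation of the local data is realised, on slightly smaller discs, by a family $\kappa_t\circ f$, where $\kappa_t$ is a smooth family of diffeomorphisms and $\kappa_0=\mathrm{id}$.

In both proofs below we define a map $\Phi$ near the model $f$ by means of the charts of Lemma \ref{chart}. By that lemma, $\Phi$ is continuous and is smooth along smooth families, and the derivative of $t\mapsto\Phi(\kappa_t\circ g)$ at $t=0$ is continuous in $g$. It is therefore enough to check that this derivative is invertible for $g=f$. The set $\Phi^{-1}(0)$, restricted to a small neighbourhood of $f$, is then a class of the stated codimension.

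\subsection{Independence of the equations}
\begin{proof}[Proof of Theorem \ref{A}]
For $\ve=\pm1$, take one saddle with $\sigma=4$ and $\lambda=\ve/4$, and the excursion
\[
f(1+\xi,y)=\bigl(y/16+\xi^2,\ 1-\ve\,2^{-10}\xi\bigr).
\]
The Jacobian has sign $\ve$ on both discs. The tangency is resonant with $j=2$, and
\[
H(X,Y)=(16Y+256X^2,\ -\ve X/64).
\]
The origin is an attracting fixed point of $H$, because $DH(0)^2=-(\ve/4)\,\mathrm{Id}$. Hence $H$ maps some closed disc into its interior.

For $g$ close to $f$, use the non-reduced $2$-normal chart, and write $g=(G^1,G^2)$ near $(1,0)$. Let $z$ be the unique critical point of $x\mapsto G^1(x,0)$ near $1$, and put
\[
\mu=G^1(z,0),\qquad w=G^2(z,0),\qquad c=\partial_yG^1(z,0).
\]
Define
\[
\Phi(g)=(\sigma\lambda-\ve,\ \mu,\ \sigma^2cw-z),
\]
with the fourth component $a_1+\sigma^2b_1$ when $\ve=1$. If $\Phi(g)=0$, then $g$ has a resonant tangency. Its H\'enon map is close to that of $f$, so Theorem A$'$ applies.

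Deform $f$ near $V$ to $(\sigma xe^{t_4xy},\lambda(1+t_1)y)$, and add $t_2+t_3y$ to the first component of the excursion. For $\ve=-1$, omit $t_4$. The normal chart does not change, by the last assertion of Lemma \ref{chart}. So $\Phi$ takes the value $(\ve t_1,t_2,16t_3)$, followed by $t_4$ when $\ve=1$. Its derivative is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take the multipliers $(\sigma,\lambda)$ to be
\[
P_0:(4,3^{-11}),\quad P_1:(5,3^{-11}),\quad Q_0:(4,5^{-2}),\quad Q_1:(5,4^{-2}),
\]
and take the excursions
\[
T_i(1+\xi,y)=(\xi,1+y),\qquad F_i(1+\xi,y)=(y+y^2,1-\xi).
\]
All these maps preserve orientation, and the four saddles contract area. The equations (B1)--(B3) hold. So does \eqref{open}, because $5^7<3^{11}$ and $5^2<4^{2.4}$. At each saddle, $\sigma$ and $\lambda$ are multiplicatively independent. Hence Lemma \ref{chart} gives reduced $7$-normal charts for all $g$ close to $f$.

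Let $\Phi(g)\in\mathbb R^{56}$ consist of the following quantities.
\begin{itemize}
\item The four differences $\sigma(Q_i)-\sigma(P_i)$ and $\lambda(Q_i)-\sigma(P_{i+1})^{-2}$.
\item The Taylor coefficients of $T_i(1+\xi,0)-(\xi,1)$, of orders $0$ to $3$ in the first component and $0$ to $6$ in the second.
\item The Taylor coefficients of $F_i^1(1+\xi,y)-y-y^2$ of orders $0$ to $4$.
\end{itemize}
Theorem B$'$ applies to every zero of $\Phi$ near $f$. Deform $f$ by changing the four multipliers of $Q_0$ and $Q_1$, keeping the local maps linear, and by adding the corresponding $52$ monomials to the excursions. The charts do not change. Hence $\Phi$ is a linear isomorphism in the deformation parameters.
\end{proof}

\section{Necessity of the resonance}\label{s6}
The idea, which goes back to Gavrilov and Shilnikov \cite{GS72}, is that an orbit without resonance misses the tip of the fold and is therefore expanded.

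\begin{prop}\label{null}
Let $L\ge1$ and $\delta=(\log\sigma)/(10L^2)$. Let $\mathcal P$ be a set of pairs $(n,n')$ with $L^{-1}\le n'/n\le L$, only finitely many of which satisfy \eqref{Liou}. Then the tame points with $(n_k,n_{k+1})\in\mathcal P$ for all large $k$ form a null set.
\end{prop}

\begin{proof}
Along a passage through $V$, the coordinate $|x_i|$ grows geometrically and $|y_i|$ decays geometrically. So $\sum_i|x_iy_i|\to0$ as the length tends to infinity. Consequently, the starting points of the late passages of a tame orbit satisfy $(\sigma^{n_k}x,y)\to(z,w)$, and Lemma \ref{pass} applies to them.

Write the end point of a passage of length $n$ as $(z+\xi,\lambda^n(w+\eta))$. Let $(\bar x,\bar y)$ be its image under $f^m$. Let $n'$ be the length of the next passage, and let $(\xi',\eta')$ be the coordinates of its end point. Put
\[
\omega=\max\{|\lambda|^n,\sigma^{-n'}\}\le\sigma^{-n/L}.
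\]

\emph{Step 1: distance from the tip.}
Consider a late stage of an orbit as in the statement. Since $\bar x=O(\sigma^{-n'})$ and $\xi$ is small, \eqref{exc} gives $|\xi|\le C\omega^{1/2}$, where $C$ depends only on $f$. Apply the same bound to the preceding and following passages, and use Lemma \ref{pass}. We find that $\xi$, $\xi'$, $\eta$ and $n'\sigma^{-n'}$ are all $O(e^{-2\delta n})$. Thus $\bar x=z\sigma^{-n'}+O(\omega e^{-2\delta n})$, and \eqref{exc} becomes
\[
d_1\xi^2=z\sigma^{-n'}-cw\lambda^n+O(\omega e^{-2\delta n}).
\]
The ratio $|cw\lambda^n|/|z\sigma^{-n'}|$ equals $\sigma^{n'-\theta n-\tau}$. Since \eqref{Liou} fails at late stages, $|z\sigma^{-n'}-cw\lambda^n|$ is at least a constant times $\omega e^{-\delta n}$. Hence, for large $n$,
\begin{equation}\label{cell}
e^{-\delta n}\omega^{1/2}\le|\xi|\le C\omega^{1/2}.
\end{equation}
By the choice of $\delta$, this implies
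\begin{equation}\label{far}
|\lambda|^n=o(|\xi|),\qquad \sigma^{n'}|\xi|\ge\sigma^{2n'/5}.
\end{equation}

\emph{Step 2: expansion.}
Fix a small closed interval $I$ about $z$ and a large integer $n_*$. For $n,n'\ge n_*$ with $(n,n')\in\mathcal P$, call a point $(\xi,\eta)\in[-1,1]^2$ \emph{admissible} if it satisfies \eqref{cell} and $\sigma^{n'}\bar x\in I$. Call a curve \emph{horizontal} if it is a $C^1$ graph $\eta=\eta(\xi)$ in $[-1,1]^2$ with slope at most $1$ in absolute value.

On the part of a horizontal curve where \eqref{cell} holds, \eqref{exc} and \eqref{far} give
\[
\frac{d\bar x}{d\xi}=2d_1\xi\,(1+o(1)),\qquad \frac{d\bar y}{d\xi}=O(1).
\]
So $\bar x$ is monotone there for each sign of $\xi$, and the admissible points form at most two arcs. On these arcs, $|d\log|\bar x|/d\xi|$ is at least a constant times $\sigma^{2n'/5}$, while $d\log|\bar y|/d\xi=O(1)$. By Lemma \ref{pass}\,(3), each arc is sent to a horizontal curve in the $(\xi',\eta')$-plane, and $|d\xi'/d\xi|\ge\sigma^{n'/3}$.

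\emph{Step 3: measure.}
On a horizontal curve, consider the set of values of $\xi$ which admit $k$ consecutive admissible steps. Let $\Lambda_k$ be the supremum of its measure over all horizontal curves and all $n\ge n_*$. By Step 2,
\[
\Lambda_{k+1}\le2\sum_{n'\ge n_*}\sigma^{-n'/3}\Lambda_k\le\frac{\Lambda_k}{2}.
\]
By Fubini's theorem, for each $n$ the points which admit infinitely many consecutive admissible steps form a null set. By Step 1, every point in the statement has an iterate in one of these countably many null sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For the first assertion, apply Proposition \ref{null} to the set of all pairs with $L^{-1}\le n'/n\le L$, for each integer $L$.

For (1), apply it with $L=2$ to the pairs with $n'/n\in[1/2,2]$ and $|n'-n|\le J$, for each integer $J$. We obtain an integer $j$ such that $j-(\theta-1)n-\tau\to0$ along a sequence $n\to\infty$. Hence $\theta=1$ and $\tau=j$.

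For (2), note that $\theta$ and $\tau$ are smooth in the parameter $t$, by Lemma \ref{chart}. Work on a compact interval and put $\gamma_n(t)=n\theta(t)+\tau(t)$. For $r,\delta>0$, let
\[
A_n=\{t:\ |\gamma_n'(t)|\ge r,\ \mathrm{dist}(\gamma_n(t),\mathbb Z)\le e^{-\delta n}\}.
\]
The first two derivatives of $\gamma_n$ are $O(n)$. So we can divide the interval into $O(n)$ pieces, on each of which $\gamma_n'$ varies by at most $r/2$ and $\gamma_n$ varies by $O(1)$. On a piece which meets $A_n$, we have $|\gamma_n'|\ge r/2$. Hence $A_n$ has measure $O(ne^{-\delta n})$. By the Borel--Cantelli lemma, almost every $t$ lies in only finitely many $A_n$, for all rational $r,\delta>0$.

If $(\theta'(t),\tau'(t))\ne(0,0)$, then $|\gamma_n'(t)|$ is bounded away from zero for large $n$. For almost every such $t$, therefore, \eqref{Liou} has only finitely many solutions for each $\delta>0$. The first assertion completes the proof.
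\end{proof}

\appendix
\section{Normal charts}\label{apdx}
We use the following fact in dimension one.

\begin{lem}\label{1d}
Let $\zeta$ be a smooth embedding of a compact interval into itself, with $\zeta(0)=0$ and $|\zeta'|<1$. Let $A\neq0$ satisfy $A\,\zeta'(0)^l\ne1$ for all $l\ge1$. For every smooth $v$ with $v(0)=0$, there is a unique smooth $u$ with $u(0)=0$ and
\[
A\,u\circ\zeta-u=v .
\]
The solution depends smoothly on parameters, and continuously on the family of data.
\end{lem}

\begin{proof}
Choose $r\in(\sup|\zeta'|,1)$ and an integer $L$ with $|A|r^L<1$. The Taylor coefficients of $u$ of orders $1,\dots,L-1$ solve a triangular linear system with diagonal entries $A\zeta'(0)^l-1$. Subtracting the resulting polynomial, we may assume that $u$ and $v$ are $O(s^L)$. The only possible solution is then
\[
u=-\sum_{n\ge0}A^n\,v\circ\zeta^n .
\]
The map $\zeta^n$ and each of its derivatives, in $s$ and in the parameters, are $O(r^n)$. So each derivative of $v\circ\zeta^n$ is $O(r^{Ln})$. The series therefore converges in $C^\infty$, locally uniformly in the data.
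\end{proof}

\begin{proof}[Proof of Lemma \ref{chart}]
Start from a chart whose axes are tangent to the invariant manifolds of $f$ at $p$. For $g$ close to $f$, the local unstable and stable manifolds are graphs $y=U(x)$ and $x=S(y)$. They depend smoothly on parameters, and continuously on the family. In the coordinates $(x-S(y),y-U(x))$ both axes are locally invariant. Hence $g=(\sigma xe^\alpha,\lambda ye^\beta)$ with $\alpha(0)=\beta(0)=0$, where $\sigma,\lambda$ are the multipliers of $g$.

A change of coordinates $(x,y)\mapsto(xe^u,ye^v)$ replaces $\alpha$ by $\alpha+u\circ g-u$, and $\beta$ by $\beta+v\circ g-v$. We describe the choice of $u$; that of $v$ is the same.

First solve $u\circ g-u=-\alpha$ on each axis, with $u(0)=0$. This is Lemma \ref{1d} with $A=1$, applied to $g$ on the $y$-axis and to $g^{-1}$ on the $x$-axis. Extend the solution by $u(x,y)=u(x,0)+u(0,y)$. The new $\alpha$ and $\beta$ vanish on both axes, so they are divisible by $xy$. This is a $1$-normal chart, and $g$ is now linear on the axes.

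Suppose that we have an $i$-normal chart with $1\le i<N$, and with remainder $(xy)^i\varphi$ in $\alpha$. Take $u=(xy)^i\hat u$. Then
\[
u\circ g-u=(xy)^i\bigl((\sigma\lambda)^ie^{i(\alpha+\beta)}\,\hat u\circ g-\hat u\bigr),
\]
and $\alpha+\beta=0$ on the axes. Put $a_i=\varphi(0)$. By the non-resonance hypothesis and Lemma \ref{1d}, we can solve
\[
(\sigma\lambda)^i\,\hat u\circ g-\hat u=a_i-\varphi
\]
on each axis, with $\hat u(0)=0$. Extend $\hat u$ as before. The change of coordinates multiplies $xy$ by a factor which equals $1$ modulo $(xy)^i$. So it alters the earlier terms $a_l(xy)^l$ only by multiples of $(xy)^{i+1}$, and the new chart is $(i+1)$-normal. For the reduced variant, add the constant $a_i/(1-(\sigma\lambda)^i)$ to $\hat u$. This removes the term $a_i(xy)^i$.

Only finitely many of the non-resonance conditions can fail near $f$, so they all persist. Every step is uniquely specified, uses only $g$ near $V$, and has the stated dependence on $g$. Each change of coordinates is a diffeomorphism once $R$ is small enough. If $g$ already has the required form, then $U$, $S$, $u$ and $v$ all vanish. If $f$ has that form, they are small for $g$ close to $f$, and $R$ need not be shrunk.
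\end{proof}

\end{document}
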